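# Kakeya maximal estimates beyond the Katz–Tao exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge5$ we prove a Kakeya maximal estimate in $\mathbb R^n$ at a dimension greater than $1+0.5998(n-1)$. The previous bound, due to Hickman–Rogers–Zhang and Zahl, was $(0.5857\ldots)n+O(1)$. In high dimensions our result also improves the Katz–Tao bound $(0.5969\ldots)n+O(1)$ for the Minkowski dimension of Kakeya sets. In $\mathbb R^6$ it improves Wolff's maximal estimate.

## 1. Introduction

The *Kakeya maximal estimate holds in $\mathbb R^n$ at dimension $d$* if, with $p=d/(d-1)$,
$$
\Big\|\sum_{T\in\mathbb T}\chi_T\Big\|_{p}\le C_\varepsilon\,\delta^{-(n-1-n/p)-\varepsilon}\Big(\sum_{T\in\mathbb T}|T|\Big)^{1/p}\tag{$\mathrm K_p$}
$$
for every $\varepsilon>0$ and every direction-separated family $\mathbb T$ of $\delta$-tubes. This implies that Kakeya sets have Hausdorff dimension at least $d$. The conjecture is that one can take $d=n$.

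### Previous results

For $n\ge5$, the best maximal estimate I know of is due to Hickman, Rogers and Zhang [HRZ] and, independently, Zahl [Z]. It holds at dimension
$$
d_0(n)=\max_{2\le k\le n}\min\Big\{n-k+2,\ \frac{n^2+n+k^2-k}{2n}\Big\}=(2-\sqrt2)n+O(1).
$$
For $n=6$ this equals Wolff's bound $4$ [W].

Let $\alpha=1.67513\ldots$ be the largest root of $\alpha^3-4\alpha+2=0$. Developing Bourgain's arithmetic method [B], Katz and Tao [KT] proved that Kakeya sets have Minkowski dimension at least $1+(n-1)/\alpha$ and Hausdorff dimension at least $(2-\sqrt2)(n-4)+3$. Their maximal estimate holds at the smaller dimension $(4n+3)/7$.

Recent progress has been in low dimensions. Wang and Zahl [WZ] proved the set conjecture in $\mathbb R^3$. The preprints [OAI] announce the maximal conjecture in $\mathbb R^3$ and the set conjecture in $\mathbb R^4$. We do not use these results.

### The new result

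Throughout, $m=n-1$ and $a=\alpha-1$.

**Theorem 1.** *Let $n\ge5$ and*
$$
\gamma_n=\max_{k\in\mathbb Z,\ 0\le k\le n/2}\ \frac{(n-1)(n-k)+\tfrac12\,a\,k(2n-k-1)}{\alpha n-ak}.
$$
*Then $(\mathrm K_p)$ holds for all $p\ge1+1/\gamma_n$. Thus the maximal estimate holds at dimension $d(n)=1+\gamma_n$, and Kakeya sets in $\mathbb R^n$ have Hausdorff dimension at least $d(n)$. Moreover,*
$$
d(n)>1+c_*(n-1),\qquad c_*=\frac{2-\sqrt{3-a^2}}{a}=0.59980\ldots
$$

The maximal estimate is new for $n=6,11,13,15,16,18$ and all $n\ge20$. In the remaining dimensions it does not improve on $d_0(n)$. The Hausdorff and Minkowski bounds are new for $n=18$ and all $n\ge20$. The values below are truncated.

| $n$ | previous maximal bound | previous Hausdorff or Minkowski bound | $d(n)$ |
|---|---|---|---|
| 6 | 4 | 4.171 | 4.026 |
| 11 | 7 | 7.100 | 7.021 |
| 13 | 8.153 | 8.272 | 8.222 |
| 15 | 9.4 | 9.443 | 9.421 |
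| 16 | 10 | 10.029 | 10.020 |
| 18 | 11.055 | 11.201 | 11.218 |
| 20 | 12.3 | 12.372 | 12.419 |
| 21 | 13 | 13 | 13.019 |
| 26 | 16 | 16 | 16.016 |
| 50 | 30 | 30.251 | 30.412 |
| 100 | 59.11 | 60.099 | 60.402 |

### Method and credit

Section 2 proves an inequality for the differential entropy of a random line with a marked point. Its algebraic skeleton is the "corner" iteration of [KT, §4]. The new feature is that the heights of the slices are sampled from the configuration itself, and all Jacobians are tracked. This gives the sharp dependence on density that a maximal estimate requires. Oberlin [O] earlier obtained X-ray estimates from the Katz–Tao method, and entropy formulations of sum-difference inequalities appear in Green–Ruzsa [GR].

Section 3 splits an arbitrary configuration into small pieces while cutting each line few times. It is a variant of the partitioning algorithms of Guth [G], [HRZ] and [Z], and needs no broadness hypothesis.

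Section 4 applies the entropy inequality inside the pieces. This combination is what takes the exponent past $1/\alpha$.

Besides standard facts about entropy and semialgebraic sets, we use two external results: polynomial partitioning and the multiscale polynomial Wolff axioms. Both are stated in Section 3.

## 2. An entropy inequality for lines

We write $h$ for differential entropy. Call a random vector $Z$ *regular* if it has a density $f$ with $\int f|\log f|<\infty$, and $\mathbb E\log(1+|Z|)<\infty$. Gibbs' inequality
$$
h(Z)\le-\mathbb E\log\varphi(Z)+\log\textstyle\int\varphi
$$
bounds entropy from above in terms of the logarithmic moment. Together with the chain rule, this shows that marginals and almost all conditional laws of a regular vector are regular. So are conditionally independent couplings of regular vectors over a common marginal.

We use the chain rule, the fact that conditioning reduces entropy, and the formula
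$$h(\Psi(Z))=h(Z)+\mathbb E\log|\det D\Psi(Z)|$$
for birational maps $\Psi$.

A *line* is a pair $L=(X,V)\in\mathbb R^m\times\mathbb R^m$, and $L(t)=X+tV$. A *flag* is a regular random vector $(L,T)$ with $T\in[0,1]$. Its *point* is $P=(L(T),T)\in\mathbb R^n$. Put
$$
H=h(L),\qquad \tau=h(T\mid L)\le0,\qquad q=h(P)-\tau,\qquad M=h(X\mid V).
$$
The map $(L,T)\mapsto(P,V)$ preserves volume, so $h(V\mid P)=H-q$.

In this section, $x\preceq y$ means that for every $\varepsilon>0$ we have $x\le y+\varepsilon|\tau|+K_\varepsilon$, with $K_\varepsilon$ independent of the flag. For $1<\beta\le2$, let $\mathsf X(\beta)$ be the assertion that all flags satisfy
$$
H+m\tau\preceq\beta q+(2-\beta)M.\tag{2.1}
$$
An equivalent form is
$$
(2-\beta)\,h(V)+(\beta-1)\,h(V\mid P)+n\,h(T\mid L)\preceq h(P).\tag{2.2}
$$

**Proposition 2.** *If $n\ge5$, then $\mathsf X(\beta)$ holds for a sequence of values $\beta$ decreasing to $\alpha$.*

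### 2.1. The case $\beta=2$

Let $T'$ be a conditionally independent copy of $T$ given $L$, and put
$$\rho=\mathbb E\log|T-T'|\le0.$$
We have $\tau=h(T-T'\mid L,T')\le h(T-T')$. Gibbs' inequality with $\varphi(s)=|s|^{-1/2}1_{[-1,1]}(s)$ therefore gives $|\rho|\le2|\tau|+2\log4$.

Taking instead $\varphi(s)=|s|^{-1}e^{-\varepsilon|\log|s||}$ gives, for a real random variable $Z$,
$$
h(Z)\le\mathbb E\log|Z|+\varepsilon\,\mathbb E\big|\log|Z|\big|+\log(4/\varepsilon).\tag{2.3}
$$
Hence
$$
\tau\le h(T-T')\preceq\rho.\tag{2.4}
$$

Let $P'=(L(T'),T')$. The map $(L,T,T')\mapsto(P,P')$ has Jacobian $|T-T'|^m$, so
$$H+2\tau+m\rho=h(P,P')\le2q+2\tau.$$
With (2.4), this proves $\mathsf X(2)$.

### 2.2. The iteration

**Lemma 3.** *If $m\ge4$ and $3/2\le\beta\le2$, then $\mathsf X(\beta)$ implies $\mathsf X(\Phi(\beta))$, where*
$$\Phi(\beta)=\frac{3\beta^2+2\beta-2}{\beta^2+3\beta-2}.$$

The function $\Phi$ is increasing on $[\alpha,2]$, and
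$$\beta-\Phi(\beta)=\frac{\beta^3-4\beta+2}{\beta^2+3\beta-2}.$$
So the iterates of $\Phi$ starting from $2$ decrease to $\alpha$, and Lemma 3 implies Proposition 2.

*Proof of Lemma 3.* Fix a flag, and write $b=\beta-1$.

**Step 1: a chain of three lines.** Let $(L_1,T_1)$ be a copy of the flag. Write $L_j=(X_j,V_j)$ and $P_j=(L_j(T_j),T_j)$. For $j=2,3$, using fresh randomness each time:

- sample $V_j$ from the law of $V$ given $P=P_{j-1}$, and let $L_j$ be the line through $P_{j-1}$ with direction $V_j$;
- sample $T_j$ from the law of $T$ given $L=L_j$.

Finally, for $j=1,2,3$, sample a further time $U_j$ from the law of $T$ given $L=L_j$, and put $Q_j=(L_j(U_j),U_j)$.

The times attached to $L_j$ are $T_j$, $U_j$ and, if $j\ge2$, $T_{j-1}$. Given $L_j$, they are independent, and each forms with $L_j$ a copy of the flag. The vector $C_j=(L_1,T_1,V_2,T_2,\dots,V_j,T_j)$ has entropy
$$
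h(C_j)=H+(j-1)(H-q)+j\tau.\tag{2.5}
$$

Define $S_1=U_1-T_1$ and, for $j=2,3$,
$$
\theta_j=\frac{U_j-T_j}{U_j-T_{j-1}},\qquad S_j=\theta_jS_{j-1}.
$$
Then $\mathbb E\log|\theta_j|=0$ and $\mathbb E\log|S_j|=\rho$. For $j=1,2,3$, put
$$
\nu_j=L_j(T_j)+S_jV_1,\qquad W_j=(T_1,\dots,T_j,S_j,\nu_j).
$$
We have $\nu_1=L_1(U_1)$. Since $T_j=\theta_jT_{j-1}+(1-\theta_j)U_j$ and $L_j(T_{j-1})=L_{j-1}(T_{j-1})$,
$$
\nu_j=\theta_j\nu_{j-1}+(1-\theta_j)L_j(U_j)\qquad(j=2,3).\tag{2.6}
$$

Every vector whose entropy we take is a marginal of a birational image of the regular vector $(C_3,U_1,U_2,U_3)$. The denominators and Jacobians are products of powers of differences of two times attached to one line. Their logarithms are integrable, so all these vectors are regular.

**Step 2: upper bounds.** Put $\Lambda=h(P_1,T_2,P_3)$. The vector $(Q_1,T_1,Q_2)$ has the same law as $(P_1,T_2,P_3)$, so it also has entropy $\Lambda$. By (2.4),
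$$
\Lambda\le h(P_1)+h(P_3)+h(T_2-T_1)\preceq2q+2\tau+\rho.\tag{2.7}
$$

By (2.6), the map $(Q_j,T_j,W_{j-1})\mapsto(Q_j,W_j)$ is birational with Jacobian $|\theta_j|^{m+1}$. It therefore preserves entropy. Also, $W_1$ is a volume-preserving linear image of $(Q_1,T_1)$. Using (2.4) to account for $T_j$, we get
$$
h(Q_2,W_2)\preceq\Lambda+\rho,\qquad h(Q_3,W_3)\preceq q+\tau+h(W_2)+\rho.\tag{2.8}
$$

**Step 3: entropy of the times.** Put $\sigma_j=h(S_j\mid C_j)$. Let $j\in\{2,3\}$. Given $C_j$, the variables $U_j$ and $S_{j-1}$ are independent, and the law of $S_{j-1}$ depends only on $C_{j-1}$. Hence
$$
h(U_j,S_j\mid C_j)=h(U_j,S_{j-1}\mid C_j)=\tau+\sigma_{j-1}.\tag{2.9}
$$
In particular, $\sigma_j\ge h(S_j\mid C_j,U_j)=\sigma_{j-1}$. Since $\mathbb E|\log|S_3||\le5|\rho|$, inequality (2.3) gives $h(S_3)\preceq\rho$. Thus
$$
\tau=\sigma_1\le\sigma_2\le\sigma_3\preceq\rho.\tag{2.10}
$$
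As $(L_j,W_j)$ is a function of $(C_j,S_j)$, we also have
$$
\tau_j:=h(U_j\mid L_j,W_j)\ge h(U_j\mid C_j,S_j)=\tau+\sigma_{j-1}-\sigma_j.\tag{2.11}
$$
Since $\tau_j\le0$, it follows that $|\tau_j|=O(1+|\tau|)$.

**Step 4: lower bounds.** The map $C_2\mapsto(L_2,V_1,T_1,T_2)$ preserves volume. Replacing $V_1$ by $\nu_2$ has Jacobian $|S_2|^m$. So (2.5) and (2.9) give
$$
h(L_2,U_2,W_2)=2H-q+4\tau+m\rho.\tag{2.12}
$$

The map $C_3\mapsto(L_1,L_3,T_1,T_2,T_3)$ has Jacobian $|T_2-T_1|^m$. Replacing $V_1$ by $\nu_3$ has Jacobian $|S_3|^m$. Therefore
$$h(X_1,L_3,U_3,W_3)=h(C_3)+\tau+\sigma_2+2m\rho.$$
Since $(L_3,W_3)$ determines $V_1$, we have $h(X_1\mid L_3,U_3,W_3)\le M$. Hence
$$
h(L_3,U_3,W_3)\ge3H-2q+4\tau+\sigma_2+2m\rho-M.\tag{2.13}
$$

Next let $x_3=L_3(T_3)$. Then
$$
\begin{aligned}
h(W_3,x_3,X_1)&=h(L_1,T_1,T_2,P_3,S_3)+m\rho\\
&\ge h(V_1,P_1,T_2,P_3)+\sigma_3+m\rho\\
&=(H-q)+\Lambda+\sigma_3+m\rho.
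\end{aligned}
$$
The last equality holds because $V_1$ is independent of $(T_2,P_3)$ given $P_1$. Moreover,
$$h(x_3\mid W_3)\le h(x_3\mid T_3)=h(P)-h(T)\le q,$$
and $h(X_1\mid W_3,x_3)\le M$ because $(W_3,x_3)$ determines $V_1$. Therefore
$$
h(W_3)\ge\Lambda+H-2q+\sigma_3+m\rho-M.\tag{2.14}
$$

**Step 5: applying the hypothesis.** For $j=2,3$, apply $\mathsf X(\beta)$ to the law of $(L_j,U_j)$ given $W_j$, and average over $W_j$. The averaged error is $\varepsilon|\tau_j|+K_\varepsilon$, which is acceptable by Step 3. Since $h(X_j\mid V_j,W_j)\le M$, we obtain
$$
h(L_j\mid W_j)+m\tau_j\preceq\beta\big(h(Q_j\mid W_j)-\tau_j\big)+(2-\beta)M.
$$
By the chain rule, this is
$$
h(L_j,U_j,W_j)+(m+b)\tau_j+b\,h(W_j)\preceq\beta\,h(Q_j,W_j)+(2-\beta)M.\tag{2.15}
$$

**Step 6: combining the inequalities.** Set
$$
\tilde H=H+m\tau,\quad\Delta=\rho-\tau,\quad\Delta_j=\sigma_j-\tau,\quad\lambda=\Lambda-3\tau,\quad y_j=h(W_j)-(j+1)\tau.
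$$
By (2.7) and (2.10), we have $\lambda\preceq2q+\Delta$ and $0\le\Delta_2\le\Delta_3\preceq\Delta$.

Insert (2.8) and (2.11)–(2.13) into (2.15) for $j=2$ and $j=3$, and rewrite (2.14). This gives
$$
\begin{aligned}
2\tilde H-q+m\Delta-(m+b)\Delta_2+by_2&\preceq\beta(\lambda+\Delta)+(2-\beta)M,\\
3\tilde H-2q+2m\Delta+\Delta_2+(m+b)(\Delta_2-\Delta_3)+by_3&\preceq\beta(q+y_2+\Delta)+(3-\beta)M,\\
\tilde H-2q+\lambda+m\Delta+\Delta_3&\le y_3+M.
\end{aligned}
$$
Add these with weights $\beta$, $b$ and $b^2$. The terms $y_2$ and $y_3$ cancel. The net coefficient of $\lambda$ on the right is $\beta^2-b^2>0$, so we may replace $\lambda$ by $2q+\Delta$. The coefficients of $\Delta_2$ and $\Delta_3$ on the left are $-m$ and $-bm$, so we may replace both by $\Delta$. The result is
$$
(\beta^2+3\beta-2)\tilde H+(\beta+1)(mb-2\beta+1)\Delta\preceq(3\beta^2+2\beta-2)q+(4\beta-\beta^2-2)M.
$$
We have $mb-2\beta+1\ge2\beta-3\ge0$ and $0\preceq\Delta$, so the $\Delta$ term can be dropped. Dividing by $\beta^2+3\beta-2$ gives
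$$\tilde H\preceq\Phi(\beta)q+(2-\Phi(\beta))M.\qquad\square$$

## 3. A decomposition into grains

### 3.1. The discrete model

Let $N$ be a power of two. An *$N$-family* is a set $\mathbb L$ of lines $l(t)=x_l+tv_l$ with distinct directions $v_l\in N^{-1}\mathbb Z^m\cap[-1,1]^m$. In particular, $\#\mathbb L\lesssim N^m$. Write $\bar l(t)=(l(t),t)$.

An *incidence* is a pair $(l,t)\in\mathbb L\times\{0,\dots,N-1\}$. Its *point* is
$$\pi(l,t)=(\lfloor l(t)\rfloor,t)\in\mathbb Z^n,$$
which lies within $\sqrt n$ of $\bar l(t)$. Let $\mu_{\mathbb L}(z)$ be the number of incidences with point $z$.

From now on $\varepsilon>0$ is arbitrarily small, and $x\lessapprox y$ means $x\le C_\varepsilon N^{C\varepsilon}y$ with $C$ independent of $\varepsilon$. For $\gamma>0$, let $\mathsf K(\gamma)$ be the assertion that all $N$-families satisfy
$$
\sum_z\mu_{\mathbb L}(z)^{1+1/\gamma}\lessapprox N^{m/\gamma}\,\#\mathbb L.
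$$
Nonzero multiplicities lie between $1$ and $O(N^m)$. Hence $\mathsf K(\gamma)$ passes to smaller values of $\gamma$, and to limits.

**Lemma 4.** *$\mathsf K(\gamma)$ implies $(\mathrm K_p)$ with $p=1+1/\gamma$.*

*Proof.* Take $N\sim1/\delta$ and dilate by $N$. After splitting $\mathbb T$ into $O(1)$ subfamilies and rotating, the directions have the form $(v,1)$ with $|v|\le1/2$, and the vectors $v$ remain distinct when rounded to $N^{-1}\mathbb Z^m$.

Each tube meets $O(1)$ slabs $\{jN\le t<(j+1)N\}$, so we may treat the slabs separately. In the slab $j=0$, each tube lies within $O(1)$ of the points $\pi(l,t)$ of a line $l$ with the rounded direction. Thus
$$\sum_T\chi_T(y)\le\sum_{|z-y|\le C}\mu_{\mathbb L}(z).$$
Undoing the dilation,
$$
\Big\|\sum_T\chi_T\Big\|_p^p\lessapprox\delta^nN^{m(p-1)}\#\mathbb T\sim\delta^{n-mp}\sum_T|T|.\qquad\square
$$

### 3.2. Algebraic tools

A *variety of degree at most $A$* is the common real zero set of polynomials whose degrees sum to at most $A$. We write $\mathcal N_A(Z)$ for the closed $A$-neighbourhood of $Z$. We use the following two results.

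**Polynomial partitioning** (Guth–Katz [GK], with points counted with multiplicity). For a finite multiset in $\mathbb R^i$ and $D\ge1$, there is a nonzero polynomial $f$ of degree at most $D$ such that each component of $\mathbb R^i\setminus Z(f)$ contains at most a fraction $C_iD^{-i}$ of the multiset.

**Multiscale polynomial Wolff axioms** ([HRZ, Theorem 1.4]; see also [Z]; both build on Katz–Rogers [KR]). Let $1\le c\le n-1$. For $1\le j\le c$, let $Z_j$ be a variety of dimension $n-j$ and degree at most $A$. Let $B_1\supseteq\dots\supseteq B_c$ be balls of radii $1\ge\lambda_1\ge\dots\ge\lambda_c\ge\varrho\ge\delta$. Then every direction-separated family of $\delta$-tubes satisfies
$$
\#\{T:\ |T\cap B_j\cap\mathcal N_\varrho(Z_j)|\ge\lambda_j|T|\text{ for all }j\}\lesssim_{A,\varepsilon}\delta^{-m-\varepsilon}\prod_{j=1}^c\frac{\varrho}{\lambda_j}.
$$

We first restate the second result in the discrete model.

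**Lemma 5.** *Let $1\le c\le n-1$ and $N\ge r_1\ge\dots\ge r_c\ge1$. Let $Z_j$ be varieties of dimension at most $n-j$ and degree at most $A$. Let $Q\subset\mathbb R^n$ have diameter $O(r_c)$. In an $N$-family, the number of lines $l$ for which some $t\in[0,N]$ satisfies*
$$
\bar l(t)\in Q,\qquad \bar l([t-r_j,t+r_j])\subset\mathcal N_A(Z_j)\quad(1\le j\le c)
$$
*is $O_{A,\varepsilon}\big(N^{m+\varepsilon}/(r_1\cdots r_c)\big)$.*

*Proof.* By adjoining planes, assume $\dim Z_j=n-j$. Split $Q$ into $O(1)$ sets of diameter at most $r_c/10$. For one such set, take balls $B_j$ of radii $r_j$, all centred at one of its points. Discard the indices with $r_j<10(A+1)$, at the cost of a constant factor.

For each remaining $j$, a tube of radius at most $1$ about a counted line has a piece of length $1.4\,r_j$ inside $B_j\cap\mathcal N_{A+1}(Z_j)$. Dilate by $(3\sqrt nN)^{-1}$ and apply the result above with $\delta\sim1/N$ and $\varrho\sim_A1/N$. $\square$

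**Lemma 6 (cut or drop).** *Let $1\le i\le n$ and $D\ge1$. Let $Z$ be a variety of dimension at most $i$ and degree at most $A$, and let $Y_0$ be a finite multiset in $\mathcal N_A(Z)$. Then there is $Y\subset Y_0$ with $\#Y\ge C_n^{-1}\#Y_0$ for which one of the following holds.*

- **Cut.** *There is a nonzero polynomial $f$ on $\mathbb R^n$ of degree at most $D$ such that $\operatorname{dist}(Y,Z(f))>\sqrt n$, and each component of $\mathbb R^n\setminus Z(f)$ contains at most $C_nD^{-i}\#Y_0$ points of $Y$.*
- **Drop.** *$Y\subset\mathcal N_{A'}(Z')$ for a variety $Z'$ of dimension at most $i-1$ and degree at most $A'$.*

*Here $A'$ depends only on $n,A,D$, and $C_n$ depends only on $n$.*

*Proof.* We use quantifier elimination and the basic dimension theory of semialgebraic sets [BCR].

First, a semialgebraic set $S$ of dimension less than $i$ and bounded complexity lies in a variety of dimension less than $i$ and bounded degree. Indeed, each coordinate projection of $S$ to $\mathbb R^i$ has empty interior and bounded complexity, so it lies in the zero set of a nonzero polynomial of bounded degree. The common zero set in $\mathbb R^n$ of these polynomials contains $S$. It has dimension less than $i$, because none of its coordinate projections to $\mathbb R^i$ has interior.

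Let $Z_{\rm reg}$ be the set of points near which $Z$ is an $i$-dimensional $C^1$ manifold. Then $\dim(Z\setminus Z_{\rm reg})<i$. For a coordinate projection $\Pi:\mathbb R^n\to\mathbb R^i$, put
$$
Z_\Pi=\{z\in Z_{\rm reg}:\ |\Pi v|>c_n|v|\text{ for all nonzero }v\in T_zZ\}.
$$
If $c_n>0$ is small enough, these relatively open sets cover $Z_{\rm reg}$. All these sets are semialgebraic of bounded complexity.

For each $y\in Y_0$ choose $z(y)\in Z$ within distance $A$ of $y$. If $z(y)\notin Z_{\rm reg}$ for at least half of $Y_0$, the drop alternative holds. Otherwise there are $\Pi$ and $Y_1\subset Y_0$ with $\#Y_1\gtrsim_n\#Y_0$ and $z(Y_1)\subset Z_\Pi$.

Apply polynomial partitioning to the multiset $\Pi(Y_1)$, obtaining a polynomial $g$. If at least half of $\Pi(Y_1)$ is at distance more than $\sqrt n$ from $Z(g)$, the cut alternative holds with $f=g\circ\Pi$.

Otherwise, for at least half of the points $y\in Y_1$, a segment of length at most $A+\sqrt n$ joins $\Pi z(y)$ to $Z(g)$. Lift this segment, starting at $z(y)$, through the local diffeomorphism $\Pi|_{Z_\Pi}$. The lift has length at most $(A+\sqrt n)/c_n$. Either it reaches $Z_\Pi\cap\Pi^{-1}Z(g)$, or it converges to a point of $\overline{Z_\Pi}\setminus Z_\Pi$. Both sets have dimension less than $i$, and complexity bounded in terms of $n,A,D$. So the drop alternative holds. $\square$

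### 3.3. The decomposition

Fix an integer $0\le k\le n/2$, and put
$$
u=\frac kn,\qquad G=k-\frac{k(k-1)}{2n}.
$$

**Proposition 7.** *Let $I$ be a set of incidences of an $N$-family $\mathbb L$, with $\#I=R\,\#\mathbb L$ and $R\ge2$. There are a subset $I'\subset I$, a partition of $\pi(I')$ into sets called grains, and on each line a collection of disjoint time intervals, called segments, that cover its incidences in $I'$, such that:*

1. *$\#I'\gtrapprox\#I$;*
2. *there are $\lessapprox R^u\#\mathbb L$ segments in total, and the incidences of $I'$ in any one segment have their points in a single grain;*
3. *each grain contains the points of $\lessapprox N^mR^{1-G}$ incidences of $I'$.*

*Proof.* Choose a large constant $D=D(n,\varepsilon)$. We modify $I'$, the grains and the segments by a sequence of *cuts* and *drops*. The *size* of a grain is the number of incidences of $I'$ whose point lies in it.

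Start with $I'=I$, one grain, and one segment per line. Put $r_0=N$ and $Z_0=\mathbb R^n$.

After $c$ drops there will be powers of two $r_0\ge\dots\ge r_c\ge1$ and a constant $A=O_{n,D}(1)$. Each grain will carry varieties $Z_0,\dots,Z_c$ of degree at most $A$, with $\dim Z_j\le n-j$, such that every incidence $(l,t)$ of the grain satisfies
$$
\bar l([t-r_j,t+r_j])\subset\mathcal N_A(Z_j)\qquad(0\le j\le c).\tag{3.1}
$$
If $c\ge1$, each grain will lie in a cube of side $r_c$. Pieces of a grain inherit its varieties.

Suppose that $s$ cuts and $c$ drops have been made. Stop if $D^{s+1}>R^u$ or $c=n-1$. Otherwise apply Lemma 6 to each grain, with $Z=Z_c$ and $i=n-c$, counting each point once for each of its incidences in $I'$. One of the two alternatives holds for grains that carry at least half of $I'$. Keep only those grains, and in each of them keep only the incidences corresponding to $Y$.

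**Cut.** Split each grain according to the components of $\mathbb R^n\setminus Z(f)$. For a retained incidence, $\bar l(t)$ and $\pi(l,t)$ lie in the same component. So it suffices to split each nonempty segment at the at most $D$ zeros of $f(\bar l(t))$. The number of segments grows by a factor of at most $2D$. The maximal grain size is multiplied by at most $C_nD^{-(n-c)}$.

**Drop.** Set $Z_{c+1}=Z'$, and enlarge $A$ so that $\bar l([t-1,t+1])\subset\mathcal N_A(Z')$ for all retained incidences. For each such incidence, take the largest power of two $r\le r_c$ for which
$$\bar l([t-r,t+r])\subset\mathcal N_A(Z').$$
Keep a fraction $\gtrsim1/\log N$ of the incidences on which $r$ has a common value $r_{c+1}$. Split the grains along a grid of cubes of side $r_{c+1}$.

The retained times in one segment are covered by $O_A(1)$ intervals of length $r_{c+1}$. This is clear if $r_{c+1}=r_c$. If $r_{c+1}<r_c$, each retained time is within $2r_{c+1}$ of the boundary of the semialgebraic set $\{t:\bar l(t)\in\mathcal N_A(Z')\}$, and this boundary has $O_A(1)$ points. Since each coordinate of $\pi(l,t)$ is monotone in $t$, each segment needs to be split into only $O_A(1)$ segments.

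**Properties 1 and 2.** Throughout the process, $D^s\le R^u\le N$. Hence the factors $O_n(1)^s$ lost in the cuts are at most $N^\varepsilon$ if $D$ is large enough. There are fewer than $n$ drops. So at every stage $\#I'\gtrapprox\#I$, and there are $\lessapprox D^s\#\mathbb L$ segments.

**Property 3.** Let $c$ be the final number of drops. Define $\kappa_j\in[0,u]$ by $D^s=R^{\kappa_j}$, where $s$ is the number of cuts preceding the $j$th drop.

Just after that drop, each segment has $O(r_j)$ incidences. Thus $R\,\#\mathbb L\lessapprox r_jR^{\kappa_j}\#\mathbb L$, that is,
$$r_j\gtrapprox R^{1-\kappa_j}.$$
At the same moment, each line has $O(r_j)$ incidences in each grain. By (3.1) and Lemma 5, every grain then has size
$$
\lessapprox\frac{N^m}{r_1\cdots r_{j-1}}\lessapprox N^mR^{-\sum_{i<j}(1-\kappa_i)}.\tag{3.2}
$$
If $c=n-1$, this proves property 3, because $1+(n-2)(1-u)\ge n/2\ge G$.

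Otherwise the process ends with $D^s\sim_DR^u$. Define
$$
F(\kappa)=n\kappa-\sum_{j\le c}(\kappa-\kappa_j)_+,\qquad e_j=1+\sum_{i<j}(1-\kappa_i)-F(\kappa_j),\qquad e=\max(0,e_1,\dots,e_c).
$$
Up to the permitted losses, all the cuts together divide the maximal size by $R^{F(u)}$, and the cuts after the $j$th drop divide it by $R^{F(u)-F(\kappa_j)}$. We may start either from the initial size $\#I\lesssim N^mR$ or from (3.2). Hence the final size is
$$\lessapprox N^mR^{1-F(u)-e}.$$

It remains to show that $F(u)+e\ge G$. Put
$$\eta_j=\frac{j(j+1)}{2n}-\sum_{i\le j}\kappa_i,\qquad\eta_0=0.$$
Direct substitution gives
$$
e_j=j-2\sum_{i<j}\kappa_i-(n-j+1)\kappa_j=(n-j+1)\eta_j-(n-j-1)\eta_{j-1}.
$$
Since $e_j\le e$ and $e\ge0$, induction gives $\eta_j\le e/2$ for all $j\le c$. Therefore
$$
F(u)=(n-c)\frac kn+\frac{c(c+1)}{2n}-\eta_c=G+\frac{(c-k)(c-k+1)}{2n}-\eta_c\ge G-\frac e2.\qquad\square
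$$

## 4. Applying the entropy inequality in the grains

**Proposition 8.** *Let $n\ge5$, and let $k,u,G$ be as in §3.3. Then $\mathsf K(\gamma)$ implies $\mathsf K(\gamma')$, where*
$$
\gamma'=\frac{m(1-u)+a(G-u+\gamma u)}{\alpha}.
$$
*For $k=0$, the conclusion $\mathsf K(m/\alpha)$ holds with no hypothesis.*

*Proof.* Let $\mathbb L$ be an $N$-family, and let $I$ be a nonempty set of incidences. Put $E=\pi(I)$ and $R=\#I/\#\mathbb L$. We will show that
$$
\#I/\#E\lessapprox N^mR^{-\gamma'}.\tag{4.1}
$$
This suffices. Indeed, apply (4.1) to all the incidences over $E=\{\mu\le\mu_{\mathbb L}<2\mu\}$. Since $\#I\ge\mu\#E$, we get
$$\mu^{1+1/\gamma'}\#E\lessapprox N^{m/\gamma'}\#\mathbb L.$$
Summing over dyadic $\mu$ gives $\mathsf K(\gamma')$.

If $R<2$, then (4.1) is trivial. So assume $R\ge2$, and apply Proposition 7.

**Step 1: blocks.** Let $J$ be the number of segments, and put
$$
R_1=\max\big\{1,\ \lfloor\min(R^{1-u},\ \#I'/(2J))\rfloor\big\}.
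$$
Then $R^{1-u}\lessapprox R_1\le R^{1-u}$. Divide the incidences of each segment into *blocks* of $R_1$ consecutive incidences, and discard the remainders. This loses at most half of $I'$.

The *length* of a block is $\max t-\min t+1$. By pigeonholing, there is a power of two $r\le N$ such that the blocks with length in $(r/2,r]$ form a set $I''$ with $\#I''\gtrapprox\#I$. Blocks on one line occupy disjoint intervals, so
$$
\text{each line has at most }3R_1\text{ incidences in }I''\text{ with a given value of }\lfloor t/r\rfloor.\tag{4.2}
$$

**Step 2: a random flag.** Choose $(l,t)$ uniformly from $I''$. Let $B$ be its block, and let $t_B$ be the first time of $B$. Put
$$
z=\pi(l,t),\qquad\omega=\lfloor rv_l\rfloor\in\mathbb Z^m,\qquad\Gamma=(\text{the grain of }z,\ \lfloor t/r\rfloor).
$$
The label $\Gamma$ is a function of $z$, and it takes at most two values on each block. At most $(N/r)^m$ lines have a given value of $\omega$.

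Let $\xi,\zeta\in[0,1)^m$ and $\vartheta\in[0,1)$ be uniform, independent of each other and of $(l,t)$. Define
$$
V=\frac{\omega+\zeta}{r},\qquad L(s)=l(t_B)+\xi+(s-t_B)V,\qquad T=t+\vartheta.
$$
Since $|V-v_l|\lesssim1/r$ and $0\le T-t_B\le r$, the point $P=(L(T),T)$ lies within $O(1)$ of $z$.

Given $\Gamma$, the vector $(L,T)$ has a bounded, compactly supported density, and $T\in[0,N]$. Dilating $\mathbb R^n$ by $1/N$ turns it into a flag and lowers both sides of (2.2) by $n\log N$. Take $\beta$ from Proposition 2, put $b=\beta-1$, apply (2.2) and average over $\Gamma$. This gives
$$
\begin{aligned}
(2-\beta)h(V\mid\Gamma)&+b\,h(V\mid P,\Gamma)+n\,h(T\mid L,\Gamma)\\
&\le h(P\mid\Gamma)+\varepsilon\big(\log N-h(T\mid L,\Gamma)\big)+K_\varepsilon.
\end{aligned}\tag{4.3}
$$

**Step 3: estimating the terms.** Write $\mathbb H$ for Shannon entropy, and put
$$x=\log\#I-m\log N.$$
In (4.4)–(4.9) and in Step 5 we suppress additive errors $O(\varepsilon\log N)+O_\varepsilon(1)$.

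Given $B$, the variables $T$ and $L$ are independent, and $\Gamma$ is a function of $T$ with at most two values. So $h(T\mid L,\Gamma)\ge h(T\mid B,\Gamma)\ge\log(R_1/2)$, that is,
$$
h(T\mid L,\Gamma)\ge(1-u)\log R.\tag{4.4}
$$
In particular, the error in (4.3) is of the permitted size.

Since $h(P\mid z)\le O(1)$ and $\Gamma$ is a function of $z$,
$$
h(P\mid\Gamma)\le\mathbb H(z\mid\Gamma)\le\log\#E-\mathbb H(\Gamma).\tag{4.5}
$$

By property 3 of Proposition 7, each value of $\Gamma$ has probability $\lessapprox N^mR^{1-G}/\#I$. Hence
$$
\mathbb H(\Gamma)\ge x+(G-1)\log R.\tag{4.6}
$$

We have $h(V\mid\Gamma)=\mathbb H(\omega\mid\Gamma)-m\log r$. By (4.2), at most $3R_1(N/r)^m$ incidences of $I''$ have a given value of $(\omega,\Gamma)$. Hence
$$
h(V\mid\Gamma)\ge x-\mathbb H(\Gamma)-(1-u)\log R.\tag{4.7}
$$

**Step 4: directions through a point.** We claim that
$$
\mathbb H(l\mid\omega,z)\le m\log(N/r)-\gamma u\log R.\tag{4.8}
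$$
This is trivial if $k=0$. For $k>0$ we use $\mathsf K(\gamma)$, and this is its only use.

For fixed $\omega$, the lines
$$l'(s)=x_l+s(rv_l-\omega),\qquad l\in\mathbb L,\ \lfloor rv_l\rfloor=\omega,$$
form an $(N/r)$-family $\mathbb L_\omega$. They satisfy
$$l(t)-t\omega/r=l'(t/r)=l'(\lfloor t/r\rfloor)+O(1).$$
Let $w(l,t)$ be the number of lines of $\mathbb L$ that have the same $\omega$ as $l$ and the same point at time $t$. By the last display,
$$
w(l,t)\le\mu_\omega^*\big(\pi(l',\lfloor t/r\rfloor)\big),\qquad\text{where }\mu^*_\omega(y)=\sum_{|y'-y|\le C}\mu_{\mathbb L_\omega}(y').
$$
By (4.2) and $\mathsf K(\gamma)$,
$$
\sum_{(l,t)\in I''}w(l,t)^{1/\gamma}\le3R_1\sum_\omega\sum_y\mu_\omega^*(y)^{1+1/\gamma}\lessapprox R_1(N/r)^{m/\gamma}\#\mathbb L.
$$
Dividing by $\#I''$ gives $\mathbb E\,w^{1/\gamma}\lessapprox(N/r)^{m/\gamma}R^{-u}$. By Jensen's inequality,
$$\mathbb H(l\mid\omega,z)\le\mathbb E\log w\le\gamma\log\mathbb E\,w^{1/\gamma},$$
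which proves (4.8).

Now $h(P\mid z)\le O(1)$, while $h(P\mid V,z)\ge h(P\mid V,l,t)=0$. So the mutual information of $V$ and $P$ given $z$ is $O(1)$. It follows that
$$
h(V\mid P,\Gamma)\ge h(V\mid P,z)\ge h(V\mid z)-O(1)=\mathbb H(\omega\mid z)-m\log r-O(1).
$$
Since $z$ determines $t$, we have $\mathbb H(\omega\mid z)=\log\#I''-\mathbb H(z)-\mathbb H(l\mid\omega,z)$. So (4.8) yields
$$
h(V\mid P,\Gamma)\ge x-\log\#E+\gamma u\log R.\tag{4.9}
$$

**Step 5: conclusion.** Insert (4.4), (4.5), (4.7) and (4.9) into (4.3). This gives
$$
x+b\,\mathbb H(\Gamma)+\big[(m+b)(1-u)+b\gamma u\big]\log R\le\beta\log\#E.
$$
The coefficient of $\mathbb H(\Gamma)$ is positive, so (4.6) gives
$$
\beta x+\big[m(1-u)+b(G-u+\gamma u)\big]\log R\le\beta\log\#E.
$$
This is (4.1) with $(\beta,b)$ in place of $(\alpha,a)$. Since $R\le N$ and $\beta$ may be taken arbitrarily close to $\alpha$, (4.1) follows. $\square$

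## 5. Proof of Theorem 1

Proposition 8 with $k=0$ gives $\mathsf K(m/\alpha)$. Now fix $0\le k\le n/2$. The map $\gamma\mapsto\gamma'$ preserves positivity and is affine with slope $au/\alpha\in[0,1)$. Iterating Proposition 8 and passing to the limit, we obtain $\mathsf K(\gamma)$ at the fixed point
$$
\gamma=\frac{m(1-u)+a(G-u)}{\alpha-au}=\frac{(n-1)(n-k)+\frac12ak(2n-k-1)}{\alpha n-ak}.
$$
Maximising over $k$ and applying Lemma 4 proves $(\mathrm K_p)$ for $p\ge1+1/\gamma_n$.

It remains to show that $\gamma_n>c_*m$. The definition of $c_*$ gives $(a+ac_*-1)^2=2a(\alpha c_*-1)$. With $u_*=1+c_*-1/a=0.1186\ldots$, it follows that
$$
1-u+a\Big(u-\frac{u^2}2\Big)-c_*(\alpha-au)=-\frac a2(u-u_*)^2.
$$
Also $G-u=m(u-u^2/2)+u(1-u)/2$. Therefore
$$
(\alpha-au)(\gamma-c_*m)=\frac a2\Big(u(1-u)-m(u-u_*)^2\Big).
$$
Let $k$ be the integer nearest to $nu_*$. For $n\ge5$ we have $1\le k\le n/2$. Hence $u(1-u)\ge m/n^2$, while $m(u-u_*)^2\le m/(4n^2)$. So $\gamma>c_*m$. $\square$

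**Comparison with earlier bounds.** Equating the two terms in the definition of $d_0(n)$ over real $k$ shows that, for $n\ge29$,
$$
d_0(n)\le2n+\tfrac32-\sqrt{2n^2+2n+\tfrac14}<(2-\sqrt2)n+0.8<1+c_*(n-1).
$$
For $n=20,22,23,24,25,27,28$, the values of $d_0(n)$ are
$$\tfrac{123}{10},\quad\tfrac{149}{11},\quad14,\quad\tfrac{355}{24},\quad\tfrac{76}5,\quad\tfrac{148}9,\quad17,$$
and each is less than $1+c_*(n-1)$. The other cases claimed in the introduction are in the table. They use $k=1$ for $n=6$, $k=2$ for $n=11,13,15,16$, and $k=3$ for $n=18,21,26$.

Finally, $c_*>1/\alpha$, and $1+c_*(n-1)>(2-\sqrt2)(n-4)+3$ for $n\ge19$. Together with the table entry for $n=18$, this gives the stated comparison with [KT].
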